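# Capillary rise with a moving contact line – Well-posedness and the Lucas–Washburn law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the rise of a viscous liquid in a vertical tube with smooth cross-section. The liquid obeys the three-dimensional Stokes equations, slips according to Navier's law and meets the wall at a prescribed angle $\theta\in(0,\pi)$. For long columns whose meniscus is initially close to the static one, we prove global existence and uniqueness. We then justify the Lucas–Washburn law: the height of the column differs from the solution of Washburn's equation by at most a fixed multiple of the width of the tube, uniformly in time. The next order is described by a shift of the length of the column, whose logarithmic divergence for small slip we compute. The main difficulty is to find estimates at the contact line which do not deteriorate as the domain becomes arbitrarily long.

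**Contents.** 1. Introduction and model. 2. Setting and norms. 3. Statement and discussion of the results. 4. Proof of Theorems 3.1–3.3. 5. Estimates in tangential Sobolev spaces. 6. Uniform estimates in a long tube. 7. The end correction.

## 1. Introduction and model

Viscous flows in which a free surface moves along a solid wall have received much attention in recent decades. With the no-slip condition such a motion in general requires infinite dissipation [15], and the usual remedy is to let the liquid slip. For rigorous results we refer to [26] for no slip and contact angle $\pi$, to [23] for the angle $\pi/2$, to [12, 13] for dynamic contact angles, and to [10] for a small prescribed angle. This paper concerns the classical example of such a flow, the rise of a liquid in a capillary tube.

Let the cross-section $\Sigma\subset\mathbb R^2$ be a bounded smooth domain with outer normal $\nu$. We choose units in which $|\Sigma|$, the viscosity and the surface tension equal $1$. The liquid occupies $\Omega_h=\{(y,z):y\in\Sigma,\ 0<z<h(t,y)\}$. We write $u=(u',u_3)$, denote the symmetric gradient by $Du$, and put $\mathbb T=2Du-pI$ and $a(\xi)=\xi/\sqrt{1+|\xi|^2}$. The model is

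$$
\begin{cases}
\operatorname{div}\mathbb T=Be_3,\quad \operatorname{div}u=0&\text{in }\Omega_h,\\
u\cdot\nu=0,\quad(\mathbb T\nu+\beta u)_{\tan}=0&\text{on the wall},\\
\mathbb Te_3=-p_0e_3&\text{at }z=0,\\
\mathbb Tn=(\operatorname{div}a(\nabla h))\,n&\text{at }z=h,\\
\partial_th=u_3-\nabla h\cdot u'&\text{at }z=h,\\
a(\nabla h)\cdot\nu=\cos\theta&\text{on }\partial\Sigma .
\end{cases}\tag{1.1}
$$

Here $n$ is the outer normal, $B\ge0$ is the Bond number, $1/\beta>0$ is the slip length and $p_0$ is the pressure at the inlet. The last line is Young's law.

We make two standing assumptions. First, the driving pressure $P:=|\partial\Sigma|\cos\theta+p_0$ is positive. Second, there is a static meniscus, that is, a function $\eta_*\in C^\infty(\overline\Sigma)$ of mean zero with

$$
\operatorname{div}a(\nabla\eta_*)=|\partial\Sigma|\cos\theta\ \text{ in }\Sigma,\qquad a(\nabla\eta_*)\cdot\nu=\cos\theta\ \text{ on }\partial\Sigma .
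$$

In a disc this holds for every $\theta$, with a spherical cap. It also holds in any $\Sigma$ if $\theta$ is close to $\pi/2$. See [6] for the general theory.

Lucas [18] and Washburn [27] assumed that the meniscus keeps its static shape and that the flow behind it is a Poiseuille flow. Its profile $w$ and the permeability $k$ are defined by

$$
-\Delta w=1\ \text{ in }\Sigma,\qquad \partial_\nu w+\beta w=0\ \text{ on }\partial\Sigma,\qquad k=\int_\Sigma w .\tag{1.2}
$$

For the height $\lambda(t)$ of the column these assumptions give

$$
\lambda\dot\lambda=k\,(P-B\lambda).\tag{1.3}
$$

In a circular tube of radius $R$ we have $k=R^2/8+R/(2\beta)$ and $P=2\cos\theta/R+p_0$. Without gravity $\lambda$ grows like $\sqrt{2kPt}$. With gravity it tends to Jurin's height $P/B$.

Equation (1.3) and its inertial variants have been analysed as ordinary differential equations in [21, 22]. Corrections due to the flow near the contact line were obtained by formal arguments in [14, 4, 5, 11, 8]. To our knowledge, it has not been proved that solutions of a free boundary problem such as (1.1) follow (1.3). The closest rigorous results are the following.

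- Solonnikov [26] solved planar quasistationary problems for the filling of a capillary with contact angle $\pi$.
- Guo and Tice [12], and in three dimensions Guo, Tice and Yang [13], proved the stability of equilibria under a dynamic law for the angle, which supplies dissipation on the contact line.
- For Young's law, Gnann, Knüpfer, Lam, Masmoudi and Sauer [10] proved local well-posedness near a planar wedge of small angle, for data satisfying two compatibility conditions.

None of these results covers (1.3), where the contact line travels an arbitrarily long distance and the resistance of the column grows without bound.

Our first result is the global existence of solutions of (1.1) for long columns, with no restriction on the size of the angle. The second and main result is the justification of (1.3) for all times, together with its first correction.

We sketch the strategy. We write (1.1) as a balance between friction and capillary forces, which is a nonlocal parabolic equation of first order for $h$. The friction operator is the sum of a rank-one operator, which is Poiseuille's resistance, and a remainder. The task is to bound this remainder uniformly in the length of the column.

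The solution cannot be expected to be smooth at the contact line [7, 10], and the energy spaces are too weak for the nonlinearity. We gain a small fraction of a derivative from Šneĭberg's extrapolation theorem [25], and one full derivative along the contact line from a commutator argument. Together they suffice, and no expansion at the edge is needed. We also take the curvature as the unknown, so that Young's law is built into the phase space. The proof closes with a contraction argument based on maximal regularity that is uniform in the aspect ratio. A scheme of this last type was used by Knüpfer and Masmoudi [16] for thin droplets governed by Darcy's law.

*Structure of the paper:* Section 2 contains the reformulation and the norms, and Section 3 the results. In Section 4 we deduce Theorems 3.1–3.3 from four propositions, which are proved in Sections 5–7. Section 7 also treats the limit of small slip.

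## 2. Setting and norms

We write $(f,g)$ for the $L^2(\Sigma)$ pairing and its extensions, $\langle f\rangle=(f,1)$ and $\Pi f=f-\langle f\rangle$. A dot over a space means mean zero in $y$. Constants $c,C>0$ depend only on $\Sigma,\theta,\beta,p_0$, unless stated otherwise.

### 2.1. Reduction to the profile and to a fixed domain

A field $\varphi\in H^1(\Omega_h)^3$ is *admissible* if $\operatorname{div}\varphi=0$ and $\varphi\cdot\nu=0$ on the wall. Put

$$
\mathfrak a(u,\varphi)=\int_{\Omega_h}2Du:D\varphi+\beta\int_{\rm wall}u\cdot\varphi,\qquad V_h\varphi=(\varphi_3-\nabla h\cdot\varphi')|_{z=h}.
$$

If $p$ is replaced by $p+Bz-p_0$, the first four lines of (1.1) say that $u$ is admissible and that, for all admissible $\varphi$,

$$
\mathfrak a(u,\varphi)=(\sigma(h),V_h\varphi),\qquad \sigma(h):=\operatorname{div}a(\nabla h)-Bh+p_0 .\tag{2.1}
$$

The *friction operator* $\mathcal D(h)$ assigns to $V$ the normal stress which produces it. More precisely, there is to be an admissible $v=v[V]$ with

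$$
V_hv=V,\qquad \mathfrak a(v,\varphi)=(\mathcal D(h)V,V_h\varphi)\quad\text{for all admissible }\varphi.\tag{2.2}
$$

Proposition 4.1 shows that this determines $v[V]$ and $\mathcal D(h)V$. Then (1.1) becomes

$$
\mathcal D(h)\,\partial_th=\sigma(h)\ \text{ in }\Sigma,\qquad a(\nabla h)\cdot\nu=\cos\theta\ \text{ on }\partial\Sigma.\tag{2.3}
$$

For large $L$ let $I=(-L,0)$, $K=\Sigma\times I$ and $W=\partial\Sigma\times I$. Fix $M$ and a smooth $\chi$ with $\chi(0)=1$, $\chi=0$ on $(-\infty,-M]$ and $|\chi'|(1+\|\eta_*\|_\infty)\le\frac12$. For $h$ close to $L+\eta_*$ we map $K$ onto $\Omega_h$ by

$$
(y,z)\mapsto(y,L+z+\psi),\qquad \psi=\chi(z)(h(y)-L),\qquad j=1+\partial_z\psi .
$$

Fields are pulled back componentwise and keep their names. The derivatives become $\nabla_y-j^{-1}\nabla_y\psi\,\partial_z$ and $j^{-1}\partial_z$, and we mark the transformed operators by a superscript $\psi$. Thus

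$$
\mathfrak a(v,\varphi)=\int_K2j\,D^\psi v:D^\psi\varphi+\beta\int_Wj\,v\cdot\varphi,
$$

$$
j\operatorname{div}^\psi v=\operatorname{div}_y(jv')+\partial_z(v_3-\nabla_y\psi\cdot v').\tag{2.4}
$$

The flux through a section is $Q(v)(z)=\int_\Sigma(v_3-\nabla_y\psi\cdot v')\,dy$. We collect the constraints in

$$
\mathcal Bv=\big(\Pi(j\operatorname{div}^\psi v),\ v\cdot\nu|_W,\ Q(v),\ \Pi V_hv\big).
$$

If $v\cdot\nu=0$, then $\partial_zQ(v)=\langle j\operatorname{div}^\psi v\rangle$. Also $Q(v)(0)=\langle V_hv\rangle$. Hence $v$ is admissible with $V_hv=V$ if and only if $\mathcal Bv=(0,0,\langle V\rangle,\Pi V)$. Prescribing $Q$ in place of its derivative is what makes the estimates uniform in $L$.

### 2.2. Norms for the profile

For $r>0$ we set $H^{-r}=(H^r)^*$. Let $Z_1=\nabla^\perp d$, where $d\in C^\infty(\overline\Sigma)$ equals the distance to $\partial\Sigma$ in a collar of the boundary. Let $Z_2=\nabla^\perp(\chi_0y_1)$, where $\chi_0\in C_c^\infty(\Sigma)$ equals $1$ outside a thinner collar. At every point of $\overline\Sigma$ one of these two fields is nonzero. Their flows preserve $\overline\Sigma$, the area, and the arc length on $\partial\Sigma$.

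Composition with the flows in the variable $y$ defines groups $U_1(\tau),U_2(\tau)$ on the Sobolev spaces over $\Sigma$, $\partial\Sigma$, $K$ and $W$, and by transposition on their duals. They commute with $\Pi$ and act trivially on functions of $z$.

For such a space $H$, let $H_Z$ be the intersection of the domains of the two generators. It is a Hilbert space, with

$$
\|f\|_{H_Z}^2=\|f\|_H^2+\|Z_1f\|_H^2+\|Z_2f\|_H^2 .
$$

We write $X^r=H^r(\Sigma)_Z$ and $X^r(K)=H^r(K)_Z$, and similarly on $W$ and $\partial\Sigma$. The profile will lie in $X^{3/2+s}$ for a small $s>0$.

### 2.3. Norms for the velocity and the pressure

For $|r|\le\frac14$ let

$$
\mathbf M^r=\dot H^r(K)\times H^{1/2+r}(W)\times H^{1+r}(I)\times\dot H^{1/2+r}(\Sigma),
$$

$$
\mathbf Y^r=H^{1+r}(K)^3\times(\mathbf M^{-r})^*,\qquad \mathbf F^r=(H^{1-r}(K)^3)^*\times\mathbf M^r .
$$

The Stokes problem with prescribed normal velocity corresponds to the operator

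$$
\mathbb S_h(v,\mu)=\big(\mathfrak a(v,\cdot)+\mu(\mathcal B\,\cdot),\ \mathcal Bv\big),\qquad \mu=(\mu_1,\dots,\mu_4).
$$

Norms on $K,W,I$ are defined by restriction from $\Sigma\times\mathbb R$, $\partial\Sigma\times\mathbb R$, $\mathbb R$, and by duality. Reflection at $z=0$ and $z=-L$ gives extension operators that are bounded uniformly in $L$. Therefore $\mathbf Y^r$ and $\mathbf F^r$ are complex interpolation scales with constants independent of $L$.

### 2.4. Notion of solution

A *solution* of (1.1) on $[0,T)$ is a positive function

$$
h\in C([0,T);X^{3/2+s})\cap C^1([0,T);X^{1/2+s})
$$

which satisfies Young's law and $\partial_th=V_hu$, where $u(t)$ solves (2.1). By Lemma 5.2, $\sigma(h)\in H^{-1/2}$ and $V_h$ maps $H^1$ to $H^{1/2}$. So $u(t)$ is well defined by Korn's inequality and the Lax–Milgram lemma. Lemma 5.2 also shows that $\nabla h$ and $\partial_th$ are continuous up to the wall.

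## 3. Statement and discussion of the results

### 3.1. Statement of results

We write $\ell=\langle h\rangle$ for the mean height. For small $B$, let $\eta_B$ be the static meniscus with gravity, normalized to mean zero (see Proposition 4.2).

**Theorem 3.1 (Global well-posedness).** *There are $s\in(0,\frac14]$, $\delta>0$ and $L_0$ with the following property. Let $h_0\in X^{3/2+s}$ satisfy Young's law, and suppose that*

$$
\ell_0:=\langle h_0\rangle\ge L_0,\qquad 0\le B\ell_0\le P,\qquad \|h_0-\ell_0-\eta_*\|_{X^{3/2+s}}\le\delta .
$$

*Then (1.1) has a unique solution on $[0,\infty)$ with $h(0)=h_0$. The velocity $u(t)$ is continuous up to the contact line. Moreover $\ell\ge\ell_0/2$ and*

$$
\|h-\ell-\eta_B\|_{X^{3/2+s}}+\|\partial_th\|_{X^{1/2+s}}\le Ce^{-ct}\|h_0-\ell_0-\eta_B\|_{X^{3/2+s}}+C\,\frac{|P-B\ell|}{\ell}.\tag{3.1}
$$

The condition $B\ell_0\le P$ says that the column does not start above Jurin's height. Young's law is the only compatibility condition. Here and below, the constants are independent of $t$, $B$ and $h_0$.

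**Theorem 3.2 (Lucas–Washburn law).** *In the setting of Theorem 3.1, let $\lambda$ solve (1.3) with $\lambda(0)=\ell_0$. Then*

$$
\sup_{t\ge0}\ \sup_{y\in\Sigma}|h(t,y)-\lambda(t)|\le C .
$$

*If $B>0$, then $h(t)\to P/B+\eta_B$ exponentially in $X^{3/2+s}$, with rate at least $cB^2$.*

To the next order, the two ends of the column act like an additional piece of tube.

**Theorem 3.3 (End correction).** *There is $\ell_*\in\mathbb R$, depending only on $\Sigma,\theta,\beta$, such that the solution of*

$$
(\lambda_*+\ell_*)\dot\lambda_*=k(P-B\lambda_*),\qquad\lambda_*(0)=\ell_0,
$$

*satisfies, in the setting of Theorem 3.2 and for all $t\ge0$,*

$$
|\ell(t)-\lambda_*(t)|\le C\,\frac{1+\log(\lambda(t)/\ell_0)}{\lambda(t)}\le\frac C{\ell_0}.
$$

*In particular, if $B=0$, then $\ell(t)=\sqrt{2kPt}-\ell_*+O(t^{-1/2}\log t)$ as $t\to\infty$.*

**Theorem 3.4 (Small slip).** *Let $\partial_\tau$ be the derivative along $\partial\Sigma$. As $\beta\to\infty$,*

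$$
\frac{\ell_*}k=\frac{2\sin^2\theta}{\theta-\sin\theta\cos\theta}\Big(\int_{\partial\Sigma}\frac{d\tau}{\sqrt{1+|\partial_\tau\eta_*|^2}}\Big)\log\beta+O\big(\sqrt{\log\beta}\big).
$$

In terms of the aspect ratio $1/\ell_0$, the relative error of (1.3) is thus of first order, and that of the corrected equation is of second order, uniformly in time. Theorem 3.2 is sharp even for the mean height: if $B=0$, then $\ell-\lambda\to-\ell_*$, and $\ell_*\ne0$ for large $\beta$.

Both logarithmic [5] and linear [11] growth in $\beta$ have been proposed for the additional friction. Theorem 3.4 confirms the logarithm, with the function of $\theta$ predicted formally in [4, 8]. The integral equals $|\partial\Sigma|$ for a circular tube. In general it accounts for the inclination of the contact line.

Our results do not include inertia, nor the initial stage in which the column is shorter than $L_0$. The threshold $L_0$ depends on the slip length.

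### 3.2. Formal derivation

Testing (2.1) with $u$ gives $\mathfrak a(u,u)=(\sigma(h),\partial_th)$. Suppose that $h\approx\ell+\eta_B$ and that $u\approx\dot\ell\,v_P$ away from the ends, where

$$
v_P=k^{-1}w(y)\,e_3 .
$$

Then the right-hand side is approximately $(P-B\ell)\dot\ell$. By (1.2), $v_P$ dissipates $1/k$ per unit length, so the left-hand side is approximately $\ell\dot\ell^2/k$. This is (1.3). The excess dissipation at the meniscus and at the inlet contributes $\ell_*\dot\ell^2/k$.

## 4. Proof of Theorems 3.1–3.3

We first state the estimates on which the proofs rest. They are established in the later sections.

**Proposition 4.1 (Friction operator).** *There are $s\in(0,\frac14]$, $\delta_1>0$ and $L_1$ such that the following holds for $L\ge L_1$ and $\|h-L-\eta_*\|_{X^{3/2+s}}<\delta_1$. For $V\in X^{1/2+s}$, (2.2) has a unique solution with $\mathcal D(h)V\in X^{s-1/2}$, and $v[V]$ is continuous on $\overline{\Omega_h}$. The operator $\mathcal D(h)$ is symmetric, and*

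$$
\mathcal D(h)V=\frac Lk\langle V\rangle+R_L(h)V,\qquad R_L(h):X^{1/2+s}\to X^{s-1/2}.
$$

*The operator $\Lambda(h)=\Pi\mathcal D(h):\dot X^{1/2+s}\to\dot X^{s-1/2}$ is invertible. The maps $h\mapsto R_L(h)$ and $h\mapsto\Lambda(h)^{-1}$ are smooth. They and their first two derivatives are bounded uniformly in $L$.*

We fix this $s$ and set $E_1=\dot X^{s-1/2}$, $E_0=\dot X^{s-3/2}$. Define $J(\eta,B)$ by

$$
(J(\eta,B)v,\varphi)=(a'(\nabla\eta)\nabla v,\nabla\varphi)+B(v,\varphi).
$$

**Proposition 4.2 (Curvature as a coordinate).** *For small $f\in E_1$ and small $B$ there is a unique $\eta=\eta(f,B)$ near $\eta_*$ in $\dot X^{3/2+s}$ which satisfies Young's law and*

$$
\Pi\big(-\operatorname{div}a(\nabla\eta)+B\eta\big)=f .
$$

*It depends smoothly on $(f,B)$, and we put $\eta_B=\eta(0,B)$. Near $(\eta_*,0)$, $J$ is a smooth map into the isomorphisms $\dot X^{1/2+s}\to E_0$. If $\eta_i=\eta(f_i,B)$, then*

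$$
f_1-f_2=\int_0^1J\big(\eta_2+\tau(\eta_1-\eta_2),B\big)\,d\tau\ (\eta_1-\eta_2).\tag{4.1}
$$

**Proposition 4.3 (Linear operator).** *Let $A_L=J(\eta_*,0)\Lambda(L+\eta_*)^{-1}$. For $L\ge L_1$ and $\operatorname{Re}\omega\ge0$, the operator $\omega+A_L:E_1\to E_0$ is bijective, and*

$$
|\omega|\|f\|_{E_0}+\|f\|_{E_1}\le C\|(\omega+A_L)f\|_{E_0}.
$$

**Proposition 4.4 (Resistance).** *There is $\ell_*$ such that $\langle\mathcal D(L+\eta_*)1\rangle=(L+\ell_*)/k+O(e^{-cL})$.*

### 4.1. Proof of Theorem 3.1

*Step 1: The reduced system.* Write $h=\ell+\eta$ with $\eta=\eta(f,B)$. By Young's law, $\sigma(h)=P-B\ell-f$. For $L$ close to $\ell$ put

$$
b(h)=\Pi\mathcal D(h)1,\qquad g=\Lambda^{-1}b,\qquad\rho=\langle R_L1\rangle-(b,g).
$$

By the symmetry of $\mathcal D$, the mean-free part and the mean of (2.3) are

$$
\Lambda\,\partial_t\eta+\dot\ell\,b=-f,\qquad \langle\mathcal D1\rangle\dot\ell+(b,\partial_t\eta)=P-B\ell .\tag{4.2}
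$$

Let $f$ be continuous in $E_1$. By (4.1), $f$ is $C^1$ in $E_0$ if and only if $\eta$ is $C^1$ in $\dot X^{1/2+s}$, and then $\partial_tf=J\partial_t\eta$. Hence, for large $L$, (2.3) is equivalent to

$$
\dot\ell=\frac{P-B\ell+(f,g)}{L/k+\rho},\qquad \partial_tf=-J\big(\Lambda^{-1}f+\dot\ell\,g\big).\tag{4.3}
$$

With $\xi=\ell-L$ and $x=(f,\xi)$, we write this as

$$
\partial_tf+A_Lf=G_1(x),\qquad\dot\xi=G_2(x).
$$

Put $m(\ell)=P/\ell-B$. Let $\varepsilon$ be small, and assume $L\ge1/\varepsilon$ and $B\le\varepsilon$. On the set $\|f\|_{E_1}+|\xi|<\varepsilon$, the map $G=(G_1,G_2)$ takes values in $E_0\times\mathbb R$ and satisfies

$$
\|G(0)\|\le C|m(L)|,\qquad\|G'\|\le C\varepsilon,\qquad\|G''\|\le C.\tag{4.4}
$$

Indeed, $G_2$ and its first two derivatives are $O(1/L+B)$. Furthermore $G_1=(A_L-J\Lambda^{-1})f-G_2Jg$, and $\|A_L-J\Lambda^{-1}\|\le C\varepsilon$.

*Step 2: One time step.* By Proposition 4.3, $-A_L$ generates an analytic semigroup on $E_0$. It decays exponentially on $E_0$ and on $E_1$, uniformly in $L$. The domain $E_1$ is dense because $E_0$ is reflexive. Fix $T$ such that $\|e^{-TA_L}\|_{E_1\to E_1}\le\frac18$.

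Let $\mathcal C(E)$ be the space of $f\in C([0,T];E)$ with finite norm

$$
\sup_t\|f(t)\|_E+\sup_{0<t<t'\le T}t^{1/2}\,\frac{\|f(t')-f(t)\|_E}{(t'-t)^{1/2}} .
$$

We use maximal regularity in these spaces [19, Section 4.3]. For $F\in\mathcal C(E_0)$ and $f(0)\in E_1$, the solution of $\partial_tf+A_Lf=F$ belongs to $\mathcal C(E_1)\cap C^1([0,T];E_0)$, and

$$
\|f\|_{\mathcal C(E_1)}\le C\big(\|f(0)\|_{E_1}+\|F\|_{\mathcal C(E_0)}\big).
$$

The constant depends only on $T$ and on the bounds for $A_L$ and its resolvent.

By (4.4), $G$ has Lipschitz constant $C\varepsilon$ as a map from the ball of radius $\varepsilon/2$ in $\mathcal C(E_1\times\mathbb R)$ to $\mathcal C(E_0\times\mathbb R)$. We fix $\varepsilon$ small. The contraction principle then gives $\varepsilon_1>0$ such that, if $\xi(0)=0$ and $\|f(0)\|_{E_1}+|m(L)|\le\varepsilon_1$, there is a solution in this ball. It satisfies

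$$
\|x\|_{\mathcal C}\le C\big(\|f(0)\|_{E_1}+|m(L)|\big),\qquad \|f(T)\|_{E_1}\le\tfrac14\|f(0)\|_{E_1}+C_1|m(L)|.\tag{4.5}
$$

For the second bound, note that $f(T)-e^{-TA_L}f(0)$ has norm at most $C|m(L)|+C\varepsilon\|x\|_{\mathcal C}$.

*Step 3: Iteration.* We apply Step 2 on $[nT,(n+1)T]$ with $L=\ell(nT)$. Put $f_n=\|f(nT)\|_{E_1}$ and $m_n=|m(\ell(nT))|$.

We may assume that $\varepsilon$ is so small that $|(f,g)|\le P/4$. Since $B\ell_0\le P$, (4.3) gives $\dot\ell>0$ whenever $\ell=\ell_0/2$. Thus $\ell\ge\ell_0/2$ and $m_n\le3P/\ell_0$. By (4.5),

$$
f_n\le f_0+6C_1P/\ell_0\le C(\delta+1/L_0).
$$

For small $\delta$ and large $L_0$, the hypotheses of Step 2 therefore hold for every $n$, and the solution is global.

On the $n$-th interval we have $|m(\ell(t))-m(\ell(nT))|\le C\ell_0^{-2}(f_n+m_n)$. For large $L_0$, this and (4.5) imply

$$
f_{n+1}-4C_1m_{n+1}\le\tfrac12\,(f_n-4C_1m_n).
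$$

Hence $f_n\le2^{-n}f_0+4C_1m_n$. The same two estimates, applied within the interval, now give

$$
\|f(t)\|_{E_1}\le Ce^{-ct}f_0+C|m(\ell(t))|.\tag{4.6}
$$

Together with (4.2), (4.3) and Proposition 4.2, this proves (3.1).

*Step 4: Uniqueness.* Suppose that another solution agrees with ours up to time $t_0$. By continuity, both solve (4.3) with $L=\ell(t_0)$ and stay in the set of (4.4) on some interval $[t_0,t_0+\tau]$, $\tau\le1$. Proposition 4.3 and Plancherel's theorem give maximal regularity in $L^2(E_0)$. Thus the difference $\bar x$ of the two solutions satisfies

$$
\|\bar x\|_{L^2(E_1\times\mathbb R)}\le C\varepsilon\|\bar x\|_{L^2(E_1\times\mathbb R)}
$$

on this interval. So it vanishes there, provided $\varepsilon$ was chosen small enough. ∎

### 4.2. Proof of Theorem 3.2

At each time we may use (4.3) with $L=\ell(t)$. By (4.6),

$$
|\dot\ell-k\,m(\ell)|\le C\ell^{-1}|m(\ell)|+Ce^{-ct}.\tag{4.7}
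$$

We have $\dot\lambda=km(\lambda)$, $0\le m(\lambda)\le P/\lambda$ and $m(\ell)-m(\lambda)=-P(\ell-\lambda)/(\ell\lambda)$. Hence $E=|\ell-\lambda|$ satisfies, for almost every $t$,

$$
\dot E\le\frac P{\ell\lambda}\Big(-kE+C+\frac{CE}\ell\Big)+Ce^{-ct}\le\frac P{\ell\lambda}\Big(C-\frac k2E\Big)+Ce^{-ct}.
$$

Since $E(0)=0$, it follows that $E\le C$. The function $h-\ell$ is bounded by (3.1), so the first claim is proved.

If $B>0$, then $\ell\le\lambda+C\le C/B$. Since $m'(\ell)=-P/\ell^2$, (4.7) gives

$$
\frac d{dt}|m(\ell)|\le-cB^2|m(\ell)|+Ce^{-ct}.
$$

The second claim now follows from (3.1). ∎

### 4.3. Proof of Theorem 3.3

The function $\lambda_*\ge\ell_0$ also satisfies (4.7). So $\ell$, $\lambda$ and $\lambda_*$ differ by at most $C$.

Let $\kappa=1/\ell+e^{-ct}$. Since $B\le C/\ell$, (3.1) gives

$$
\|\eta-\eta_*\|_{X^{3/2+s}}+\|\partial_th\|_{X^{1/2+s}}\le C\kappa .
$$

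By Propositions 4.1 and 4.4,

$$
\langle\mathcal D(h)1\rangle=\frac{\ell+\ell_*}k+O(\kappa),\qquad (b(h),\partial_t\eta)=\frac d{dt}\big(b(\ell+\eta_*),\eta-\eta_*\big)+O(\kappa^2).
$$

Define

$$
Y=\tfrac12(\ell+\ell_*)^2-\tfrac12(\lambda_*+\ell_*)^2+k\big(b(\ell+\eta_*),\eta-\eta_*\big),\qquad\gamma=\frac{2kB}{\ell+\lambda_*+2\ell_*}.
$$

Then $cB/\lambda\le\gamma\le C/\ell^2$ and $|Y(0)|\le C$. The second equation of (4.2) yields

$$
\dot Y=-kB(\ell-\lambda_*)+O(\kappa^2)=-\gamma Y+O(\lambda^{-2}+e^{-ct}).
$$

The function $\Psi=1+\log(\lambda/\ell_0)\ge1$ satisfies

$$
\dot\Psi+\gamma\Psi\ge k\,\frac{P-B\lambda}{\lambda^2}+c\,\frac B\lambda\ge\frac c{\lambda^2}.
$$

Variation of constants gives $|Y|\le C\Psi$, and hence $|\ell-\lambda_*|\le C\Psi/\lambda\le C/\ell_0$. The last assertion follows because $(\lambda_*+\ell_*)^2=(\ell_0+\ell_*)^2+2kPt$ when $B=0$. ∎

## 5. Estimates in tangential Sobolev spaces

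We call a bounded operator $S:H\to H'$ *regular* if

$$
\|U_i(\tau)S-SU_i(\tau)\|\le C|\tau|\qquad\text{for }|\tau|\le1,\ i=1,2 .
$$

Conjugation by $U_i(\tau)$ turns a differential or trace operator with smooth coefficients into one of the same type, with coefficients that are smooth in $\tau$. Therefore all such operators used below, and their transposes, are regular. So are $\Pi$ and integration in $y$.

**Lemma 5.1.** *A regular operator maps $H_Z$ boundedly to $H_Z'$. Compositions and bounded inverses of regular operators are regular. The resulting bounds depend only on the norms and regularity constants involved.*

*Proof.* In a reflexive space, $f$ lies in the domain of the generator of $U$ if and only if $\|U(\tau)f-f\|=O(\tau)$. The lemma follows from the identities

$$
USf-Sf=S(Uf-f)+(US-SU)f,\qquad US^{-1}-S^{-1}U=S^{-1}(SU-US)S^{-1},
$$

and from the Leibniz rule for commutators. ∎

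The space $H^{1/2+s}(\Sigma)$ is not an algebra. One tangential derivative repairs this.

**Lemma 5.2.** *Let $0<s\le\frac14$, $q=\frac12+s$ and $-\frac12<r\le q$. Then*

$$
\|fg\|_{H^r}\le C\|f\|_{X^q}\|g\|_{H^r},\qquad\|fg\|_{H^r}\le C\|f\|_{H^q}\|g\|_{X^r},\tag{5.1}
$$

*and $\|fg\|_{X^r}\le C\|f\|_{X^q}\|g\|_{X^r}$. Moreover $X^q\subset C(\overline\Sigma)$ and $X^{1+s}(K)\subset C(\overline K)$.*

*Proof.* Near each point of $\overline\Sigma$ there are coordinates in which one of the $Z_i$ is $\partial_1$ and the boundary, if present, is the first axis. Even reflection is bounded on $H^r$ for $-\frac12<r<\frac32$ and commutes with $\partial_1$. It therefore suffices to work in $\mathbb R^2$, with $\partial_1$ as the additional derivative.

Write $[\zeta]=(1+|\zeta|^2)^{1/2}$. By duality, (5.1) is an $L^2\times L^2\times L^2$ bound for the trilinear form on $\zeta_1+\zeta_2+\zeta_3=0$ with kernel

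$$
[\zeta_1]^{-q}[\zeta_2]^{-r}[\zeta_3]^{r}\,[\zeta_n\cdot e_1]^{-1},\qquad n=1\text{ or }n=2 .
$$

The two largest of the $[\zeta_i]$ are comparable, and $|r|\le q$. So the kernel is at most $C\sum_i[\zeta_i]^{-q}[\zeta_n\cdot e_1]^{-1}$.

For each $i$ choose $l\notin\{i,n\}$. With $\zeta_l$ fixed, the square of the $i$-th term has a uniformly bounded integral. To see this, integrate first in the direction $e_2$, using $2q>1$, and then in the direction $e_1$. The Cauchy–Schwarz inequality now proves (5.1).

For the estimate in $X^r$, write

$$
U(fg)-fg=(Uf)(Ug-g)+(Uf-f)g .
$$

Multiplication by $Uf$ is conjugate to multiplication by $f$. So the two inequalities in (5.1) bound the two terms by $C|\tau|\|f\|_{X^q}\|g\|_{X^r}$.

The embeddings hold because $[\zeta]^{-q}[\zeta\cdot e_1]^{-1}\in L^2(\mathbb R^2)$ and $[\zeta]^{-1-s}[\zeta\cdot e_1]^{-1}\in L^2(\mathbb R^3)$. On $K$ one also reflects in $z$. ∎

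We recall two facts about the Neumann problem with the smooth positive definite matrix $a_*=a'(\nabla\eta_*)$; see [17, 24]. First,

$$
\eta\mapsto\big(-\Pi\operatorname{div}(a_*\nabla\eta),\ \nu\cdot a_*\nabla\eta\big):\quad\dot H^{3/2+s}\to\dot H^{s-1/2}\times H^s(\partial\Sigma)\tag{5.2}
$$

is an isomorphism. Second, the self-adjoint realization of $J_*=J(\eta_*,0)$ in $\dot L^2$ satisfies $D(J_*^{r/2})=\dot H^r$ for $0\le r<\frac32$. By duality,

$$
J_*:\dot H^{1/2+s}\to\dot H^{s-3/2}\quad\text{is an isomorphism.}\tag{5.3}
$$

By Lemma 5.1, (5.2) and (5.3) remain true with $X$ in place of $H$.

**Proof of Proposition 4.2.** By Lemma 5.2, $X^{1/2+s}$ is a Banach algebra. The binomial series around the smooth function $1+|\nabla\eta_*|^2$ shows that $a(\nabla\eta)$ and $a'(\nabla\eta)$ are analytic functions of $\eta\in X^{3/2+s}$ near $\eta_*$, with values in this algebra. Hence

$$
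(\eta,B)\mapsto\big(\Pi(-\operatorname{div}a(\nabla\eta)+B\eta),\ a(\nabla\eta)\cdot\nu-\cos\theta\big)
$$

is analytic with values in $E_1\times X^s(\partial\Sigma)$. It vanishes at $(\eta_*,0)$, and its derivative in $\eta$ there is (5.2). The implicit function theorem gives $\eta(f,B)$.

The operator $J-B$ is the composition of three maps: the gradient $\dot X^{1/2+s}\to X^{s-1/2}$, multiplication by $a'(\nabla\eta)$ on $X^{s-1/2}$, and the transpose of $\nabla:H^{3/2-s}\to H^{1/2-s}$. By Lemmas 5.1 and 5.2, $J$ is analytic with values in the operators $\dot X^{1/2+s}\to E_0$. By (5.3) it is invertible near $(\eta_*,0)$.

Finally, $\eta_1$ and $\eta_2$ both satisfy Young's law, so Green's formula gives

$$
(f_1-f_2,\varphi)=(a(\nabla\eta_1)-a(\nabla\eta_2),\nabla\varphi)+B(\eta_1-\eta_2,\varphi)\qquad\text{for }\varphi\in H^1 .
$$

This is (4.1). ∎

## 6. Uniform estimates in a long tube

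All bounds in this section are uniform in $L\ge L_1:=2M+10$.

### 6.1. The static meniscus

Here $h=L+\eta_*$, so that $\psi$ is smooth. The operator $\mathbb S_*=\mathbb S_{L+\eta_*}:\mathbf Y^r\to\mathbf F^r$ is bounded and regular for $|r|\le\frac14$.

**Lemma 6.1.** *The operator $\mathbb S_*:\mathbf Y^0\to\mathbf F^0$ has a uniformly bounded inverse.*

*Proof.* By Brezzi's theorem [2], it suffices to show that $\mathfrak a$ is uniformly coercive and that $\mathcal B:H^1(K)^3\to\mathbf M^0$ has a uniformly bounded right inverse.

Cover $\Omega_h$, with bounded overlap, by one fixed Lipschitz domain adjacent to the meniscus and by cylinders of unit length. A rigid motion which vanishes on the wall of such a piece is zero. Korn's inequality on each piece therefore gives

$$
\mathfrak a(v,v)\ge c\|v\|_{H^1(K)}^2\qquad\text{for all }v\in H^1(K)^3.\tag{6.1}
$$

Now let $(g_1,\dots,g_4)\in\mathbf M^0$. We construct $v$ in three steps.

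(i) By the trace theorem, choose $v'$ with $v'\cdot\nu=g_2$ on $W$. Then choose $v_3$ with $V_hv=g_4+g_3(0)$.

(ii) Add $(g_3-Q(v))e_3$. This field vanishes at $z=0$ and is tangent to the wall. So both traces are preserved, and the flux becomes $g_3$.

(iii) The remaining error $\tilde g=g_1-\Pi(j\operatorname{div}^\psi v)$ has mean zero on every section. A partition of unity in $z$ splits it into functions of mean zero on cylinders of unit length. Bogovskiĭ's operator [9, Section III.3] on these cylinders gives $\phi\in H^1_0(K)^3$ with $\operatorname{div}\phi=\tilde g$ and $\|\phi\|_{H^1}\le C\|\tilde g\|_{L^2}$. Add the field $\hat v$ defined by

$$
j\hat v'=\phi',\qquad\hat v_3-\nabla_y\psi\cdot\hat v'=\phi_3 .
$$

By (2.4), $j\operatorname{div}^\psi\hat v=\tilde g$. Its traces vanish, and its flux is constant, hence zero. ∎

We use the following quantitative form of Šneĭberg's theorem ([25]; see the appendix of [1]). Let $S$ be bounded between the endpoints of two complex interpolation scales, with norms at most $N$. Suppose that it is invertible between the midpoints, with inverse of norm at most $N$. Then $S$ is invertible for all parameters within a distance $c(N)$ of the midpoint, with inverses of norm at most $C(N)$.

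For $V$ of mean zero, let $(v,\mu)$ solve $\mathbb S_*(v,\mu)=(0,(0,0,0,V))$, and put $\Lambda_*V=-\mu_4$.

**Lemma 6.2.** *There is $s\in(0,\frac14]$ such that*

$$
\mathbb S_*:\mathbf Y^s\to\mathbf F^s\qquad\text{and}\qquad\Lambda_*:\dot H^{1/2+s}\to\dot H^{s-1/2}
$$

*are isomorphisms. These operators and their inverses are uniformly bounded and uniformly regular.*

*Proof.* By Lemma 6.1 and Šneĭberg's theorem, $\mathbb S_*:\mathbf Y^r\to\mathbf F^r$ is uniformly invertible for $|r|\le s_1$, with some $s_1>0$. The inverses are consistent, because the scales are nested. So $\Lambda_*:\dot H^{1/2+r}\to\dot H^{r-1/2}$ is uniformly bounded for these $r$.

At $r=0$ we have $(\Lambda_*V,\tilde V)=\mathfrak a(v,\tilde v)$, where $\tilde v$ is the field associated with $\tilde V$. By (6.1) and the trace theorem, $\Lambda_*$ is symmetric and uniformly coercive. A second application of Šneĭberg's theorem gives $s\in(0,s_1]$. Regularity follows from Lemma 5.1. ∎

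### 6.2. Dependence on the shape

**Proof of Proposition 4.1.** *Step 1: The operator $\mathbb S_h$.* Let $\mathcal A=W^{1,\infty}(I;X^{1/2+s})$. By Lemma 5.2 this is a Banach algebra, and it acts boundedly by multiplication on

$$
X^s(K)=L^2(I;X^s)\cap H^s(I;X^0).
$$

The coefficients $\nabla_y\psi$ and $j$ are affine functions of $h$ with values in $\mathcal A$. For $h$ near $L+\eta_*$, the coefficient $1/j$ is given by a Neumann series in $\mathcal A$.

For $(v,\mu)\in\mathbf Y^s_Z$ we inspect the terms of $\mathbb S_h(v,\mu)$.

- The volume terms of $\mathfrak a(v,\varphi)+\mu_1(j\operatorname{div}^\psi\varphi)$ have the form $\int_KF:\nabla\varphi$ with $F\in X^s(K)$. Likewise $j\operatorname{div}^\psi v\in X^s(K)$.
- The friction term pairs $\varphi|_W$ with $\beta jv\in X^0(W)$, since $h\in C^1$. The constraint on $W$ does not involve $h$.
- The flux $Q$ and its transpose involve $h$ only through the factor $\chi(z)\nabla h(y)$, and $\nabla h\in X^0$ suffices to bound them.
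- At $z=0$ we have $\nabla h\cdot v'\in X^{1/2+s}$ and $\mu_4\nabla h\in X^{s-1/2}$, by Lemma 5.2.

Thus $h\mapsto\mathbb S_h\in\mathcal L(\mathbf Y^s_Z,\mathbf F^s_Z)$ is analytic near $L+\eta_*$, with uniform bounds. By Lemmas 6.2 and 5.1, the same is true of $\mathbb S_h^{-1}$ if $\delta_1$ is small.

*Step 2: Definition of $\mathcal D$.* For $V\in X^{1/2+s}$ solve $\mathbb S_h(v,\mu)=(0,(0,0,\langle V\rangle,\Pi V))$. Then (2.2) holds with $\mathcal D(h)V=-\mu_3(1)-\mu_4$, and $v\in X^{1+s}(K)^3$ is continuous.

The field $v$ in (2.2) is unique, as one sees by testing with the difference of two solutions. The stress is unique because the functions $V_h\varphi$ include all of $X^{1/2+s}$. In particular $\mathcal D(h)$ does not depend on $L$. Symmetry follows from $(\mathcal DV,\tilde V)=\mathfrak a(v[V],v[\tilde V])$.

*Step 3: Extraction of the Poiseuille flow.* The field $v_P$ is admissible for every $h$, with $Q(v_P)=1$ and $V_hv_P=w/k$. Since it does not depend on $z$,

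$$
k\,\mathfrak a(v_P,\varphi)=\int_K\nabla w\cdot\big(j\nabla_y\varphi_3-\nabla_y\psi\,\partial_z\varphi_3+\partial_z\varphi'\big)+\beta\int_Wjw\varphi_3 .
$$

By (1.2), $\int_K\nabla w\cdot\nabla_y\varphi_3+\beta\int_Ww\varphi_3=\int_K\varphi_3$. Consequently, for all $\varphi$,

$$
\mathfrak a(v_P,\varphi)=\frac1k\int_IQ(\varphi)\,dz+\mathfrak e(\varphi),\tag{6.2}
$$

where

$$
\begin{aligned}
k\,\mathfrak e(\varphi)={}&\Big[\int_\Sigma\nabla w\cdot\varphi'\Big]_{z=-L}^{z=0}+\beta\int_W\partial_z\psi\,w\varphi_3\\
&+\int_K\big(\nabla_y\psi\cdot\varphi'+\partial_z\psi\,\nabla w\cdot\nabla_y\varphi_3-\nabla w\cdot\nabla_y\psi\,\partial_z\varphi_3\big).
\end{aligned}
$$

The functional $\mathfrak e$ is supported within a distance $M$ of the ends and is affine in $h$. It is uniformly bounded in $((H^{1-s}(K)^3)^*)_Z$. The number $\mathfrak e(v_P)$ is uniformly bounded as well.

Write $v[V]=\langle V\rangle v_P+\hat v$. By (6.2), the term containing $Q$ can be absorbed into $\mu_3$, and we obtain

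$$
\mathbb S_h(\hat v,\hat\mu)=\big(-\langle V\rangle\mathfrak e,\ (0,0,0,V-\langle V\rangle w/k)\big).\tag{6.3}
$$

These data are uniformly bounded in $\mathbf F^s_Z$.

An admissible $\varphi$ with $V_h\varphi=\tilde V$ splits in the same way, as $\varphi=\langle\tilde V\rangle v_P+\hat\varphi$ with $Q(\hat\varphi)=0$. By (6.2) and (6.3),

$$
\mathfrak a(v,\varphi)=\Big(\frac Lk\langle V\rangle+\mathfrak e(v)\Big)\langle\tilde V\rangle-\big(\hat\mu_4,\tilde V-\langle\tilde V\rangle w/k\big).
$$

Therefore

$$
R_L(h)V=\langle V\rangle\mathfrak e(v_P)+\mathfrak e(\hat v)+k^{-1}(\hat\mu_4,w)-\hat\mu_4 .
$$

By Step 1, $R_L$ is analytic in $h$ with uniform bounds. Finally, $\Lambda(h)$ is the restriction of $\Pi R_L(h)$ to functions of mean zero, and $\Lambda(L+\eta_*)=\Lambda_*$. After decreasing $\delta_1$, the claims on $\Lambda(h)^{-1}$ follow from Lemmas 6.2 and 5.1. ∎

### 6.3. The resolvent

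**Proof of Proposition 4.3.** Equip $\dot H^{1/2}$ with the scalar product $(\Lambda_*\cdot,\cdot)$. The closed form $(J_*\cdot,\cdot)$ with domain $\dot H^1$ defines a self-adjoint operator $\hat A\ge c$. Its domain is $\{v\in\dot H^1:J_*v\in\dot H^{-1/2}\}$, and $\hat A=\Lambda_*^{-1}J_*$.

Since $D(\hat A^{1/2})=\dot H^1$, interpolation gives

$$
D(\hat A^s)=[\dot H^{1/2},\dot H^1]_{2s}=\dot H^{1/2+s},
$$

with uniformly equivalent norms. The part of $\hat A$ in this space is again self-adjoint. By Lemma 6.2, its domain is $J_*^{-1}\dot H^{s-1/2}$. For $\operatorname{Re}\omega\ge0$, the spectral theorem shows that $\omega+\hat A$ is bijective there, with

$$
\|\hat Av\|_{H^{1/2+s}}\le C\|(\omega+\hat A)v\|_{H^{1/2+s}} .
$$

Now put $f=J_*v$, so that $(\omega+A_L)f=J_*(\omega+\hat A)v$. By (5.3) and Lemma 6.2,

$$
\mathcal R=(\omega+A_L)^{-1}:\dot H^{s-3/2}\to\dot H^{s-1/2}
$$

is bounded uniformly in $\omega$ and $L$. It is also uniformly regular, because

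$$
U\mathcal R-\mathcal RU=\mathcal R(A_LU-UA_L)\mathcal R .
$$

By Lemma 5.1, $\mathcal R:E_0\to E_1$ is uniformly bounded. The bound for $\omega\mathcal R=I-A_L\mathcal R$ on $E_0$ follows. ∎

## 7. The end correction

In this section $h=L+\eta_*$. Let $\mathcal V_L$ be the set of $\varphi\in H^1(K)^3$ with $\mathcal B\varphi=(0,0,0,1-w/k)$. By (6.2) and (6.3) with $V=1$,

$$
\mathfrak r(L):=\langle\mathcal D(L+\eta_*)1\rangle-\frac Lk=\mathfrak e(v_P)+\min_{\varphi\in\mathcal V_L}\big(\mathfrak a(\varphi,\varphi)+2\mathfrak e(\varphi)\big).\tag{7.1}
$$

The minimizer is $\hat v$, and $\mathfrak e(v_P)$ does not depend on $L$.

### 7.1. Proof of Proposition 4.4

We use exponential weights in the manner of Combes and Thomas [3]. Let $\varpi(z)=\min(-z,z+L)$. Conjugation by $e^{c\varpi}$ changes $\mathbb S_*:\mathbf Y^0\to\mathbf F^0$ by an operator of norm $O(c)$, since each new term contains a derivative of the weight. The data in (6.3) are supported where $\varpi\le M$. For small $c$, Lemma 6.1 therefore gives

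$$
\|e^{c\varpi}\hat v\|_{H^1(K)}\le C .
$$

Multiply $\hat v$ by a function of $z$ which vanishes for $|z+L/2|\le1$ and equals $1$ for $|z+L/2|\ge2$. Since $Q(\hat v)=0$, the resulting divergence has mean zero in each of the two transition cylinders. We remove it there with Bogovskiĭ's operator. The new field lies in $\mathcal V_L$, vanishes in the middle cylinder, and attains the minimum in (7.1) up to $O(e^{-cL})$.

By changing the length of the middle cylinder, we obtain a competitor with the same energy for any $L'$ with $|L-L'|\le1$. Exchanging $L$ and $L'$, we conclude that $|\mathfrak r(L)-\mathfrak r(L')|\le Ce^{-cL}$. The proposition follows, with $\ell_*=k\lim_{L\to\infty}\mathfrak r(L)$. ∎

### 7.2. Proof of Theorem 3.4

In this proof $\beta$ is large, and the constants are independent of $\beta$ and $L$. Denote the main term in Theorem 3.4 by $\Gamma$.

*Step 1: Reduction.* We have $\int_\Sigma|\nabla w|^2+\beta\int_{\partial\Sigma}w^2=k$. By the variational characterization of $w$, $k$ lies between its values for $\beta=\infty$ and $\beta=1$. Also (6.1) is uniform in $\beta\ge1$. The Cauchy–Schwarz inequality thus gives $|\mathfrak e(\varphi)|\le C\mathfrak a(\varphi,\varphi)^{1/2}$ and $|\mathfrak e(v_P)|\le C$. By (7.1), it suffices to prove

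$$
\min_{\varphi\in\mathcal V_L}\mathfrak a(\varphi,\varphi)=\Gamma+O(\sqrt\Gamma).\tag{7.2}
$$

*Step 2: The wedge flow.* In the planar wedge $0<\vartheta<\theta$ we use the classical Stokes flow $\mathsf u=F'(\vartheta)e_r-F(\vartheta)e_\vartheta$ of [20, 15], where

$$
F''+F=-\frac{2\sin\theta\,\sin(\theta-\vartheta)}{\theta-\sin\theta\cos\theta},\qquad F(0)=F'(0)=0 .
$$

It vanishes at $\vartheta=0$. At $\vartheta=\theta$ it has normal velocity $\sin\theta$ and no shear stress. Its stress $\mathsf T$ is homogeneous of degree $-1$, and

$$
r^2\int_0^\theta2|D\mathsf u|^2\,d\vartheta=\int_0^\theta(F''+F)^2\,d\vartheta=c_\theta:=\frac{2\sin^2\theta}{\theta-\sin\theta\cos\theta}.
$$

In the energy identity on an annular sector, the terms on the two arcs cancel. Hence $\mathsf Tn=c_\theta(r\sin\theta)^{-1}n$ at $\vartheta=\theta$.

The wall and the meniscus meet at the constant angle $\theta$. So a neighbourhood $\{r<r_0\}$ of the contact line in $\overline{\Omega_h}$ is diffeomorphic to the product of this line with a sector of the wedge, by a map whose differential is an isometry at $r=0$.

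Let $\alpha$ be the inclination of the contact line, so that $\cos\alpha=(1+|\partial_\tau\eta_*|^2)^{-1/2}$. On the contact line $e_3\cdot n=\cos\alpha\sin\theta$. In terms of its arc length $dl$,

$$
\Gamma=c_\theta\log\beta\int\cos^2\alpha\,dl .
$$

Using the differential at $r=0$, we regard $\mathbf u=\cos\alpha\,\mathsf u$ and $\mathbf T=\cos\alpha\,\mathsf T$ as fields in $\mathbb R^3$, with the pressure acting isotropically. Then

$$
D\mathbf u=\cos\alpha\,D\mathsf u+O(1),\qquad\operatorname{div}\mathbf u=O(1),\qquad\operatorname{div}\mathbf T=O(1/r).
$$

Let $\chi_1(r)$ be a cut-off which equals $1$ for $r\le r_0/2$ and vanishes near $r_0$. Let $\chi_2(r)$ vanish for $r\le1/\beta$ and equal $1$ for $r\ge2/\beta$, with $|\chi_2'|\le C\beta$. Both take values in $[0,1]$.

*Step 3: Upper bound.* The field $\varphi_0=\chi_1\big(\chi_2\mathbf u+(1-\chi_2)e_3\big)$ is tangent to the wall, and it vanishes on the wall for $r\ge2/\beta$. Hence

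$$
\mathfrak a(\varphi_0,\varphi_0)=\Gamma+O(1),\qquad\|\operatorname{div}\varphi_0\|_{L^2}\le C .
$$

The function $1-V_h\varphi_0$ is uniformly Lipschitz and vanishes on $\partial\Sigma$.

We add three corrections on $K$. The first is $\varphi_1=\chi(z)(1-V_h\varphi_0-w/k)e_3$, which produces the required normal velocity.

The second is $-Q(\varphi_0+\varphi_1)\,v_P$, which removes the flux. The function $Q(\varphi_0+\varphi_1)$ vanishes at $z=0$ and has bounded support, and its derivative is the sectional mean of the divergence. It is therefore bounded in $H^1(I)$.

The third is the $H^1_0$ correction from step (iii) of Lemma 6.1, which removes the divergence.

Each correction has dissipation $O(1)$, and the sum lies in $\mathcal V_L$. This gives the upper bound in (7.2).

*Step 4: Lower bound.* Let $\varphi\in\mathcal V_L$, $N=\mathfrak a(\varphi,\varphi)^{1/2}$ and $v=\varphi+v_P$. Then $v$ is admissible, and $v\cdot n=e_3\cdot n$ on the meniscus. In the region $r<r_0$ we have

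$$
\int2|Dv|^2\le(N+C)^2,\qquad\|v\|_{H^1}+\sqrt\beta\,\|v\|_{L^2(\rm wall)}\le C(1+N).
$$

Let $S=\chi_1\chi_2\mathbf T$, with trace-free part $S^0$. Since $\operatorname{div}v=0$ and $\frac12\int|S^0|^2\le\Gamma+C$,

$$
\int_{r<r_0}2|Dv|^2\ge2\int S:Dv-\frac12\int|S^0|^2\ge2\int S:Dv-\Gamma-C .
$$

We integrate by parts in $\int S:Dv$. The meniscus contributes $\Gamma+O(1+N)$. The wall and the volume contribute at most

$$
C\int_{{\rm wall},\ 1/\beta<r<r_0}\frac{|v|}r+C\int_{r<r_0}\frac{|v|}r+C\beta^2\int_{r<2/\beta}|v|\ \le\ C(1+N).
$$

For the first term we used the Cauchy–Schwarz inequality, and for the second the embedding $H^1\subset L^3$. For the third we used the scaled Poincaré inequality

$$
\beta^2\|v\|^2_{L^2(r<2/\beta)}\le C\big(\|\nabla v\|^2_{L^2}+\beta\|v\|^2_{L^2(\rm wall)}\big).
$$

Thus $(N+C)^2\ge\Gamma-C(1+N)$, which is the lower bound in (7.2). Letting $L\to\infty$ completes the proof. ∎
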